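\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[left=1in,right=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\vt}{\mathbf{t}}
\newcommand{\vk}{\mathbf{k}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ple}{\preccurlyeq}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
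\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Hollow Vortex Filaments]{The Vortex Filament Conjecture for Hollow Vortices with Surface Tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth closed embedded curve moving by the binormal flow is a limit of exact solutions to the three-dimensional incompressible Euler equations with a thin hollow vortex core, provided that the surface tension on the core lies in an explicit range. The solutions exist on the whole time scale of the binormal flow, and the next term in their law of motion is also justified. No symmetry is imposed on the curve, which may be knotted.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Formulation of the problem}
We consider an ideal fluid of unit density filling the exterior $\Omega_t\subset\R^3$ of a moving solid torus, called the core. The core contains a gas of negligible density at a constant pressure $p_c$. The velocity $v$ and the pressure $p$ of the fluid satisfy
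\begin{equation}\label{euler}
\pd_tv+(v\cdot\nabla)v+\nabla p=0,\qquad \Div v=0,\qquad \curl v=0\qquad\text{in }\Omega_t,
\end{equation}
together with
\begin{equation}\label{bc}
\begin{cases}
v\cdot N\text{ is the normal speed of }\Gamma_t:=\pd\Omega_t,\\
p_c-p=\alpha^2\kappa\quad\text{on }\Gamma_t,\\
v\to0,\quad p\to0\quad\text{as }|x|\to\infty.
\end{cases}
\end{equation}
Here $N$ is the unit normal pointing into the fluid, $\kappa=\Div_{\Gamma_t}N$ is the mean curvature, and $\alpha^2$ is the surface tension. The circulation around the core is normalized to $2\pi$. If $v$ is extended by zero, its vorticity is the vortex sheet $(N\times v)\,dS$ on $\Gamma_t$. Such a flow is called a hollow vortex.

A straight core of radius $\eps$, with $v=e_\theta/r$ in cylindrical coordinates, is in equilibrium when
\begin{equation}\label{param}
\alpha^2=\frac{\sigma}{\eps},\qquad p_c=\frac{\sigma-\frac12}{\eps^2}.
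\end{equation}
We impose \eqref{param} with a fixed inverse Weber number $\sigma$, and let $\eps\to0$. If lengths are measured in units of $\eps$ and times in units of $\eps^2$, which we call \emph{core units}, then $\eps$ disappears from the equations. Thus $\eps\to0$ is the limit of very long vortices in one fixed physical system.

\subsection{Physical background}
Hollow vortices model cavitating vortices behind propellers and bubble rings in water. Their vibrations were computed by Kelvin \cite{Ke}, the speed of a hollow ring was found by Hicks \cite{Hi}, and the competition between rotation and capillarity was analyzed by Ponstein \cite{Po}.

Since the work of Da Rios \cite{DR}, a thin vortex of arbitrary shape has been expected to follow, in the time variable $\tau=\frac12|\log\eps|\,t$, the binormal flow
\begin{equation}\label{bf}
\pd_\tau\gamma=\pd_s\gamma\times\pd_s^2\gamma,\qquad|\pd_s\gamma|=1.
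\end{equation}
Formal derivations, including corrections which depend on the core, are given in \cite{MSa,CT}. The \emph{vortex filament conjecture}, in the form discussed in \cite{DPMW}, asks for exact Euler flows whose vorticity concentrates on a given solution of \eqref{bf}. The difficulty lies in the time scales. The core turns about $\eps^{-2}/|\log\eps|$ times while the curve moves by a unit distance, and it has to stay coherent throughout.

\subsection{Previous works}
For general curves, Jerrard--Seis \cite{JS} derived \eqref{bf} from the Euler equations under the hypothesis that the vorticity remains concentrated near some curve. The unconditional results for the Euler equations known to us use a symmetry which reduces the problem to two dimensions. See Fraenkel \cite{Fr} and Benedetto--Caglioti--Marchioro \cite{BCM} for rings, and D\'avila--del Pino--Musso--Wei \cite{DPMW} and Donati--Lacave--Miot \cite{DLM} for helices. For viscous fluids, Gallay--\v Sver\'ak \cite{GS} treated axisymmetric rings at large Reynolds number, and Fontelos--Vega \cite{FV} treated general curves at small Reynolds number. Concentration of smooth Euler vorticity on analytic surfaces was recently established by Enciso--Fern\'andez--Meyer \cite{EFM}.

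The work closest to ours is that of Meyer--Seis \cite{MSe}, who constructed thin, steadily translating, axisymmetric vortex sheets with surface tension and computed their speed. In the plane, non-circular hollow vortices with surface tension were found by Wegmann--Crowdy \cite{WC}.

For interfaces of general shape, a geometric local theory with surface tension was developed by Shatah--Zeng \cite{SZ1,SZ2}, and extended by Liu--Xin \cite{LX} to current-vortex sheets. These works show how capillarity controls a tangential slip at high frequencies. Their estimates grow at the rate $|\nabla v|$, which for a thin core only covers times of order $\eps^2$.

In this paper we prove the conjecture for hollow vortices with $\frac13<\sigma<1$. To our knowledge, this is the first unconditional derivation of the binormal flow of arbitrary closed embedded curves from the incompressible Euler equations, for any model of the core.

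\section{Main Results}

We write $\T=\R/2\pi\mathbb Z$, and use throughout
\[
\ell:=\tfrac12\log\tfrac1\eps,\qquad\tau:=\ell t,\qquad\delta:=\eps^2\ell^2.
\]
The unit tangent and the curvature vector of a curve are denoted by $\vt$ and $\vk$.

\subsection{Convergence to the binormal flow}

\begin{thm}\label{thm1}
Let $\frac13<\sigma<1$. Let $\gamma_0(\tau,s)$, $s\in\T$, be a smooth solution of \eqref{bf} on an open time interval containing $[0,T]$, embedded for $0\le\tau\le T$. Then, for all small $\eps>0$, the problem \eqref{euler}--\eqref{param} has a smooth solution with circulation $2\pi$ for $0\le t\le T/\ell$, whose interface is parametrized by
\begin{equation}\label{X}
X(\tau,s,\theta)=\gamma(\tau,s)+\eps\big(1+h(\tau,s,\theta)\big)\big(\cos\theta\,e_1(\tau,s)+\sin\theta\,e_2(\tau,s)\big).
\end{equation}
Here $(e_1,e_2)$ is an orthonormal normal frame of the curve $\gamma$. For every $n$ there is $C_n$, independent of $\eps$, such that, in the variables $(\tau,s,\theta)$,
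\[
\|\gamma-\gamma_0\|_{C^n}\le\frac{C_n}{\ell},\qquad\|h\|_{C^n}\le C_n\eps^2\ell^2,\qquad\|e_i\|_{C^n}\le C_n.
\]
Moreover, for every continuous vector field $\phi$, uniformly in $\tau\in[0,T]$,
\begin{equation}\label{conv}
\int_{\Gamma_{\tau/\ell}}(N\times v)\cdot\phi\,dS\longrightarrow2\pi\int_\T\pd_s\gamma_0\cdot\phi(\gamma_0)\,ds\qquad\text{as }\eps\to0.
\end{equation}
\end{thm}

\subsection{The refined law of motion}
For a closed curve $\gamma$, define its Biot--Savart field and Rosenhead's regularization \cite{Ro} of it by
\[
w(x)=\frac12\int_\T\frac{\gamma_s(s')\times(x-\gamma(s'))}{|x-\gamma(s')|^3}\,ds',\qquad
W_r(s)=\frac12\int_\T\frac{\gamma_s(s')\times(\gamma(s)-\gamma(s'))}{(|\gamma(s)-\gamma(s')|^2+r^2)^{3/2}}\,ds',
\]
and set
\begin{equation}\label{V}
V_\eps:=W_\eps+\Big(\frac14+\frac\sigma2\Big)\vt\times\vk.
\end{equation}

\begin{thm}\label{thm2}
The solutions of Theorem \ref{thm1} satisfy
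\[
\|\vt\times(\pd_t\gamma-V_\eps)\|_{C^n}\le C_n\eps\ell^2,\qquad\|v-w\|_{L^2(\Omega_t)}\le C\eps.
\]
\end{thm}

For a circle of radius $R$, formula \eqref{V} gives the speed $\frac1{2R}(\log\frac{8R}\eps-\frac12+\sigma)+o(1)$, which is Hicks' formula with a capillary correction (cf.\ \cite{MSe}).

\begin{rk}
The range of $\sigma$ comes from the Fourier multiplier $L$ in $\theta$ with symbol
\begin{equation}\label{L}
L_m=\sigma m^2+1-\sigma-|m|=(|m|-1)\big(\sigma(|m|+1)-1\big).
\end{equation}
It vanishes on the translations $|m|=1$, and is positive on all other modes exactly when $\frac13<\sigma<1$. The upper endpoint is the threshold of capillary instability \cite{Po}, and the lower one is a bifurcation point of planar cores \cite{WC}. We make no claim outside this range, and the conjecture for smooth vorticity without surface tension is not settled here. We construct one family of solutions for each $\gamma_0$, and do not treat all concentrated initial data.
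\end{rk}

\subsection{Main ideas}
We use capillarity to control the slip, as in the approach of Liu--Xin \cite{LX}, which goes back to Shatah--Zeng \cite{SZ2}. There the interface is described by a height function along a transversal field, and a scalar geometric quantity is followed along a conveniently chosen velocity of the interface. In its evolution equation, capillarity is a positive operator of third order, which dominates a negative operator of second order due to the slip.

We choose the velocity $\pd_tX$ of the parametrization \eqref{X}. It does not turn with the fluid, so all coefficients vary slowly, and the rotation of the core appears as a slip. We follow the normal displacement rather than the mean curvature, which does not detect translations. On a cross-section, the capillary, centrifugal and slip terms add up to
\[
|m|(\sigma m^2+1-\sigma)-m^2=|m|L_m.
\]
Hence, in our range of $\sigma$, the slip is dominated at all frequencies, and not just at high ones. In Zakharov's canonical variables \cite{Za}, this makes the linearized Hamiltonian coercive, apart from the translations of the cross-sections.

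These translations are the main issue. In core units, bending perturbs the Hamiltonian by $O(\eps\ell)$, which is far too large for times of order $\eps^{-2}/\ell$. However, the leading perturbation is odd under $\theta\mapsto\theta+\pi$, so on translations it is only $O(\delta)$. We restore positivity by adding a multiple of order $\delta$ of the angular momentum of the first harmonics. The resulting energy grows at the rate $O(\delta)$. The total amplification is therefore $e^{C\ell}$, a fixed power of $1/\eps$.

Such a loss is beaten by an approximate solution of infinite order, as in other singular limits (cf.\ \cite{dMS}, and \cite{GS} for vortex rings). We construct one, and correct it by a Nash--Moser iteration, a tool used for water waves in \cite{La}.

\subsection{Structure of the paper}
In \S\ref{sec:pre} we introduce the coordinates and the analytic tools. In \S\ref{sec:ref} the problem is reduced to a scalar equation, which is expanded and linearized. The linear estimates are proved in \S\ref{sec:lin}, and the two theorems in \S\ref{sec:non}. The appendices contain the proofs of two abstract lemmas.

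\section{Preliminaries}\label{sec:pre}

\subsection{Reference curve and tubes}\label{sec:coord}
Fix $\tau_0>0$ so that $\gamma_0$ is an embedded solution on $I=[-2\tau_0,T]$. Fix also a smooth positive orthonormal frame $(\pd_s\gamma_0,E_1,E_2)$ on $I\times\T$. A \emph{framed curve} is a smooth triple $(\gamma,e_1,e_2)$ in a small fixed $C^1$-neighborhood of $(\gamma_0,E_1,E_2)$, such that $(\vt,e_1,e_2)$ is a positive orthonormal frame. We set
\[
\lambda=|\gamma_s|,\qquad e_r=\cos\theta\,e_1+\sin\theta\,e_2,\qquad e_\theta=\vt\times e_r.
\]
A \emph{tube} is a moving surface \eqref{X}, given by a framed curve and a small smooth function $h$.

For a family $f$ indexed by $\eps$, the notation $f=O(a)$ means that $f$ and each of its derivatives in $(\tau,s,\theta)$ are bounded by a constant times $a$. Families may depend smoothly on finitely many auxiliary parameters in a compact box, and derivatives in these are then included. Each individual bound proved below uses only finitely many derivatives of the data. A family of tubes is \emph{bounded} if $\gamma,e_1,e_2=O(1)$ and $h=O(\eps)$. Note that then $\pd_t\gamma=O(\ell)$.

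Let $(s,y)$, with $y=r(\cos\theta,\sin\theta)$ and $r<2r_1$, be tubular coordinates around $\gamma_0(0,\cdot)$, where $r_1$ is small and fixed. By isotopy extension, there is a smooth family of diffeomorphisms of $\R^3$, equal to the identity outside a ball, which send $(s,y)$ to $\gamma_0+y_iE_i$. Adding a cut-off multiple of $\gamma-\gamma_0+y_i(e_i-E_i)$ gives diffeomorphisms which send $(s,y)$ to $\gamma+y_ie_i$ for $r\le r_1$. We precompose these with
\[
y\mapsto\big(1+\chi_*(r/\eps)h\big)y,
\]
where $\chi_*$ equals $1$ near $1$ and vanishes on $[2,\infty)$. This identifies $\Omega_t$ with the time-independent domain $\R^3\setminus\{r\le\eps\}$. For a bounded family, the Dirichlet integral becomes a uniformly elliptic form. On $\eps<r<r_1$, its coefficients with respect to $dy\,ds$ satisfy
\begin{equation}\label{G}
G^{yy}=\lambda\,\mathrm{Id}+O(r),\qquad G^{sy}=O(r),\qquad G^{ss}=O(1).
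\end{equation}

\subsection{The Biot--Savart field near a curve}
The vorticity $\omega$ of $w$ satisfies $\pd_t\omega=\curl(\pd_t\gamma\times\omega)$. Hence $\pd_tw=\nabla\mathfrak q$ away from the curve, where
\[
\mathfrak q(x)=-\frac12\int_\T\pd_t\gamma(s')\cdot\frac{\gamma_s(s')\times(x-\gamma(s'))}{|x-\gamma(s')|^3}\,ds'.
\]
We need the following form of a classical expansion (cf.\ \cite{CT}).

\begin{lem}\label{lem:bs}
For a bounded family and $0<r\le r_1$, it holds that
\begin{align}
w(\gamma+re_r)&=r^{-1}e_\theta+\tfrac12(\vk\cdot e_r)e_\theta+W_r+O(r|\log r|),\label{bs1}\\
r\pd_rW_r&=-\tfrac12\vt\times\vk+O(r),\label{bs2}\\
\mathfrak q(\gamma+re_r)&=-\pd_t\gamma\cdot w(\gamma+re_r)+O(\ell).\label{bs3}
\end{align}
The bounds on the remainders are also stable under $r\pd_r$.
\end{lem}

\begin{proof}
Regard $\pd_t\gamma$ as a given vector field of size $O(\ell)$ along the curve, and reparametrize the curve with constant speed. Let $\xi\in[-\pi\lambda,\pi\lambda]$ be the arclength from $\gamma(s)$, and $\mathbf c(\xi)$ the corresponding chord. Put $y=re_r$ and $D=(\xi^2+r^2)^{1/2}$. Since the curve is embedded, $|y-\mathbf c|$ is comparable to $D$. Taylor's formula gives $|\mathbf c|^2=\xi^2+O(\xi^4)$ and $2y\cdot\mathbf c=\xi^2\vk\cdot y+O(r|\xi|^3)$, as well as
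\begin{gather*}
\mathbf c'\times y=re_\theta+\xi\,\vk\times y+O(r\xi^2),\qquad\mathbf c\times\mathbf c'=\tfrac12\xi^2\,\vt\times\vk+O(|\xi|^3),\\
|y-\mathbf c|^{-3}=D^{-3}\big(1+\tfrac32\xi^2D^{-2}\,\vk\cdot y+O(D^2)\big)=(|\mathbf c|^2+r^2)^{-3/2}\big(1+O(r)\big).
\end{gather*}
These bounds are preserved by $r\pd_r$ and by the other derivatives, taken at fixed $\xi/\lambda$. Now
\[
w(\gamma+y)=\frac12\int\frac{\mathbf c'\times y+\mathbf c\times\mathbf c'}{|y-\mathbf c|^3}\,d\xi.
\]
The second summand contributes $W_r+O(r|\log r|)$. For the first one, we use
\[
\int D^{-3}d\xi=\frac2{r^2}+O(1),\qquad\int\xi D^{-3}d\xi=0,\qquad\int\xi^2D^{-5}d\xi=\frac2{3r^2}+O(1),
\]
and note that the other terms of the integrand are $O(r/D)$. This proves \eqref{bs1}. Next,
\[
r\pd_rW_r=-\tfrac32r^2\int\big(\tfrac12\xi^2\,\vt\times\vk+O(|\xi|^3)\big)D^{-5}d\xi,
\]
which gives \eqref{bs2}. Finally, $\mathfrak q+\pd_t\gamma(s)\cdot w$ is the integral of a function of size $O(\ell|\xi|(r+\xi^2)D^{-3})$, and \eqref{bs3} follows.
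\end{proof}

\subsection{Exterior Neumann problems}
Let $\dot H^1$ be the space of $\phi\in L^6(\Omega_t)$ with $\nabla\phi\in L^2(\Omega_t)$. Sobolev's inequality outside $\{r<r_1/2\}$, followed by integration in $r$, gives
\begin{equation}\label{trace}
\|\phi\|_{L^2(\eps<r<r_1)}\le C\|\nabla\phi\|_{L^2},\qquad\|\phi\circ X\|_{L^2(ds\,d\theta)}\le C\ell^{1/2}\|\nabla\phi\|_{L^2}.
\end{equation}

\begin{lem}\label{lem:neu}
For a bounded family of tubes, suppose that $\varphi\in\dot H^1$ satisfies
\[
\int_{\Omega_t}\nabla\varphi\cdot\nabla\phi\,dx=\int_{\eps<r<r_1}(a_1\cdot\nabla_{s,y}\phi+a_0\phi)\,dy\,ds+\int_{\T^2}g\,\phi\circ X\,ds\,d\theta
\]
for all $\phi\in\dot H^1$, where $a_0,a_1=O(M/r)$ and $g=O(M)$. Then $\|\nabla\varphi\|_{L^2}\le CM\ell^{1/2}$ and $\varphi\circ X=O(M\ell)$.
\end{lem}

\begin{proof}
Work on the time-independent domain. By \eqref{trace}, the right-hand side and its derivatives in $\tau$ and in the parameters have norms at most $CM\ell^{1/2}$ in $(\dot H^1)^*$. The corresponding derivatives of the coefficients are bounded. The Lax--Milgram lemma and induction then bound $\varphi$ and these derivatives by $CM\ell^{1/2}$ in $\dot H^1$.

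Translations in $s$ and $\theta$, cut off in $r_1<r<2r_1$, are diffeomorphisms of the domain. Composing with them turns $s$ and $\theta$ into two more parameters, for which the same bounds hold. We conclude by \eqref{trace} and Sobolev embedding on $\T^2$.
\end{proof}

\subsection{Tame estimates with polynomial constants}
Let $\C$ be the space of smooth vector-valued functions on $[a,T]\times\T$, or on $[a,T]\times\T^2$, which vanish to infinite order at $\tau=a$. Write $\|\cdot\|_n$ for the $C^n$ norm. Given $\Lambda\ge2$, the notation $A\ple B$ means that $A\le\Lambda^KB$, where $K$ may depend on the number of derivatives involved, but not on $\eps$. We shall use $\Lambda=2$ and $\Lambda=1/\eps$.

Let $\X^j=\prod_iH^{s_i+j}$ be a scale of Sobolev spaces in the spatial variables, with $s_i\ge0$ and with norms equivalent to the usual ones in the sense of $\ple$. Let $\mu\ge1$. Consider operators $\LL(\tau):\X^{j+\mu}\to\X^j$, smooth in $\tau$, which depend on a function $u\in\C$ with $\|u\|_d\le\Lambda^{-K_0}\le1$. With $[u]_n=1+\|u\|_{n+d}$, we make the following assumptions.
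\begin{itemize}
\item[(L1)] For all integers $i,j\ge0$, $\LL:\X^{j+\mu}\to\X^j$ is Fredholm of index zero, and
\begin{align*}
\|(\pd_\tau^i\LL)U\|_{\X^j}&\ple[u]_{i-1}\|U\|_{\X^{j+\mu}}+[u]_{i+j-1}\|U\|_{\X^\mu},\\
\|U\|_{\X^{j+\mu}}&\ple\|\LL U\|_{\X^j}+[u]_j\|U\|_{\X^0}.
\end{align*}
\item[(L2)] There are quadratic forms $\E$, smooth in $\tau$, with $\|U\|_{\X^0}^2\ple\E(U)\ple\|U\|_{\X^0}^2$ and
\[
|(\pd_\tau\E)(U)|+|\E(\LL U,U)|\le C(\log\Lambda)\,\E(U).
\]
\item[(L3)] $\E\big((\pd_\tau\LL)U\big)^{1/2}\le C\,\E(\LL U)^{1/2}+\Lambda^K\|U\|_{\X^0}$.
\end{itemize}

\begin{lem}\label{lem:lin}
Under \emph{(L1)--(L3)}, for each $g\in\C$ the equation $\pd_\tau U=\LL U+g$ has a unique solution $U\in\C$. For some fixed $d'$ and all $n$, it satisfies $\|U\|_n\ple\|g\|_{n+d'}+\|u\|_{n+d'}\|g\|_{d'}$.
\end{lem}

\begin{defi}
A $C^2$ map $\Phi$ from a ball $\{u\in\C:\|u\|_{2d}\le\Lambda^{-K_0}\}$ to $\C$, with $d\ge1$ and $\Phi(0)=0$, is \emph{tamely invertible} if $\Phi'(u)$ has a right inverse $\mathcal I(u)$ and, for all $n$,
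\begin{gather}
\|\Phi(u)\|_n\ple\|u\|_{n+d},\qquad\|\Phi'(u)\xi\|_d\ple\|\xi\|_{2d},\qquad\|\Phi''(u)(\xi,\xi)\|_d\ple\|\xi\|_{2d}^2,\label{tame1}\\
\|\mathcal I(u)g\|_n\ple\|g\|_{n+d}+\|u\|_{n+d}\|g\|_d.\label{tame2}
\end{gather}
\end{defi}

\begin{lem}\label{lem:nm}
Let $\Phi$ be tamely invertible. There are $n_1,K_1$, independent of $\eps$, with the following property. If $g\in\C$ satisfies $\|g\|_{n_1}\le\Lambda^{-K_1}$, and $\|g\|_n\ple1$ for all $n$, then $\Phi(u)=g$ has a solution in the ball. For each $n$ there is $n'$ such that $\|u\|_n\ple\|g\|_{n'}$.
\end{lem}

These lemmas are quantitative versions of standard results, and are proved in the appendices.

\section{Reformulation of the Problem}\label{sec:ref}

\subsection{The Bernoulli function}
Given a tube, let $\varphi\in\dot H^1$ solve
\[
\Delta\varphi=0\quad\text{in }\Omega_t,\qquad N\cdot\nabla\varphi=(\pd_tX-w)\cdot N\quad\text{on }\Gamma_t,
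\]
and define
\begin{equation}\label{vp}
v=w+\nabla\varphi,\qquad p=-\mathfrak q-\pd_t\varphi-\tfrac12|v|^2.
\end{equation}
Then $v$ has circulation $2\pi$, and \eqref{euler}--\eqref{bc} hold, except possibly for the condition on the pressure at $\Gamma_t$. By \eqref{param}, that condition is $\B=0$, where
\begin{equation}\label{B}
\B:=\big(-\eps^2p-\sigma\eps\kappa\big)\circ X+\sigma-\tfrac12.
\end{equation}

\begin{prop}\label{prop:exp}
For a bounded family of tubes, write $h=\eps\eta$ and $A=\pd_t\gamma-W_\eps$. Then
\begin{align}
\eps\,v\circ X&=e_\theta+\eps\Big[W_\eps+(A\cdot e_r+\eta_\theta)e_r+\big(\tfrac12\vk\cdot e_r-A\cdot e_\theta+(|\pd_\theta|-1)\eta\big)e_\theta\Big]+O(\delta),\label{expv}\\
\B&=-\eps\big[2(\pd_t\gamma-V_\eps)\cdot e_\theta+L\eta\big]+O(\delta).\label{expB}
\end{align}
\end{prop}

\begin{proof}
For $h=0$, the normal is $e_r$ and the principal curvatures are $1/\eps$ and $-\vk\cdot e_r/(1-\eps\vk\cdot e_r)$. Perturbing by $h=O(\eps)$ gives
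\begin{equation}\label{geo}
\begin{gathered}
N=e_r-\eps\eta_\theta e_\theta+O(\eps^2),\qquad dS=\eps\lambda(1+O(\eps))\,ds\,d\theta,\\
\eps\kappa=1-\eps(\vk\cdot e_r+\eta+\eta_{\theta\theta})+O(\eps^2).
\end{gathered}
\end{equation}
By Lemma \ref{lem:bs}, we have $W_\eps,A=O(\ell)$ and
\begin{equation}\label{wX}
w\circ X=\eps^{-1}e_\theta+(\tfrac12\vk\cdot e_r-\eta)e_\theta+W_\eps+O(\eps\ell).
\end{equation}
Hence $N\cdot\nabla\varphi=g_0+O(\eps\ell)$, where $g_0=A\cdot e_r+\eta_\theta=O(\ell)$ has zero mean in $\theta$. The planar exterior Neumann problem with datum $g_0$ is solved by
\[
\varphi_0=-\eps\sum_{m\ne0}|m|^{-1}(\eps/r)^{|m|}\,\widehat g_0(m)e^{im\theta},\qquad\varphi_0=O(\eps^2\ell/r),\quad\nabla_y\varphi_0=O(\eps^2\ell/r^2).
\]
Let $\chi(r)$ equal $1$ for $r\le r_1/2$ and vanish near $r_1$. For $\phi\in\dot H^1$,
\[
\int\lambda\nabla_y\varphi_0\cdot\nabla_y(\chi\phi)\,dy\,ds=-\eps\int\lambda g_0\,\phi\circ X\,ds\,d\theta.
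\]
Compare this with the weak formulation for $\varphi$. By \eqref{G} and \eqref{geo}, the difference $\varphi-\chi\varphi_0$ satisfies the hypothesis of Lemma \ref{lem:neu} with $M=\eps^2\ell$. Therefore
\begin{equation}\label{phi}
\|\nabla(\varphi-\chi\varphi_0)\|_{L^2}\le C\eps^2\ell^{3/2},\qquad\varphi\circ X=-\eps|\pd_\theta|^{-1}g_0+O(\delta).
\end{equation}
The tangential gradient of $\varphi$ is thus $(-A\cdot e_\theta+|\pd_\theta|\eta)e_\theta+O(\delta/\eps)$. Adding its normal derivative and \eqref{wX} proves \eqref{expv}.

On $\Gamma_t$, we have $\pd_t\varphi=\pd_t(\varphi\circ X)-\pd_tX\cdot\nabla\varphi=O(\ell^2)$. Also, $\eps^2\mathfrak q=-\eps\,\pd_t\gamma\cdot e_\theta+O(\delta)$ by \eqref{bs3}. Inserting these relations, \eqref{expv} and \eqref{geo} into \eqref{B} yields
\[
\B=\eps\big[-2A\cdot e_\theta+(\tfrac12+\sigma)\vk\cdot e_r+(|\pd_\theta|-1)\eta+\sigma(\eta+\eta_{\theta\theta})\big]+O(\delta).
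\]
This is \eqref{expB}, because $\vk\cdot e_r=(\vt\times\vk)\cdot e_\theta$.
\end{proof}

\subsection{Evolution of the central curve}
Let $r_*=\eps^\beta$, where $\beta\in(0,\frac12)$ will be fixed in Proposition \ref{prop:fil}, and set
\[
\widetilde V=c_\eps\,\vt\times\vk+\ell^{-1}W_{r_*},\qquad c_\eps=1-\beta+\frac{1+2\sigma}{4\ell}.
\]
Integrating \eqref{bs2} in $r$ gives
\begin{equation}\label{Vt}
V_\eps=\ell\widetilde V+O(\eps^\beta),\qquad\widetilde V=\vt\times\vk+O(1/\ell).
\end{equation}
A direct variation shows that $\gamma_s\times\widetilde V$ is the $L^2(ds)$-gradient of
\begin{equation}\label{H}
H(\gamma)=c_\eps\int_\T|\gamma_s|\,ds+\frac1{4\ell}\iint_{\T^2}\frac{\gamma_s(s)\cdot\gamma_s(s')}{(|\gamma(s)-\gamma(s')|^2+r_*^2)^{1/2}}\,ds\,ds'.
\end{equation}

For small $u=(u_1,u_2)$, let $\gamma=\gamma_0+u_iE_i$, and obtain its frame from $(\vt,E_1,E_2)$ by the Gram--Schmidt process. Define
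\[
\F(u):=\Big(E_i\cdot\big(\gamma_s\times(\pd_\tau\gamma-\widetilde V)\big)\Big)_{i=1,2}.
\]
By \eqref{bf} and \eqref{Vt}, $\F(0)=O(1/\ell)$. The projection of the normal plane of $\gamma$ onto that of $\gamma_0$ is invertible. Hence
\[
-2(\pd_\tau\gamma-\widetilde V)\cdot e_\theta=\mathsf M(u)\F(u)\cdot(\cos\theta,\sin\theta)
\]
for an invertible matrix $\mathsf M(u)$, which is a smooth function of $(\tau,s,u,u_s)$.

Let $\Pi$ be the projection onto the harmonics $|m|=1$ in $\theta$. The operator $L$ is invertible on the range of $1-\Pi$. Splitting the remainder in \eqref{expB} accordingly, we obtain
\begin{equation}\label{split}
\B=\eps\ell\,\mathsf M(u)\big[\F(u)-\eps^\beta\RR_1(u,\eta)\big]\cdot(\cos\theta,\sin\theta)-\eps L\big[\eta-\eps\ell^2\RR_2(u,\eta)\big],
\end{equation}
where $\RR_1,\RR_2=O(1)$ on bounded families.

Since auxiliary parameters are allowed, the derivatives of $\RR_i$ and $\F$ in directions of size $O(1)$ are also $O(1)$. Thus, for two bounded families with $u,u'\to0$ in $C^\infty$,
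\begin{equation}\label{lip}
(u,\eta)-(u',\eta')=O(a)\quad\Longrightarrow\quad\RR_i(u,\eta)-\RR_i(u',\eta')=O(a).
\end{equation}

\subsection{Variation of the interface}\label{sec:var}
Here the framed curve is fixed and has constant speed, that is, $\lambda=\lambda(\tau)$. We work in core units and keep the same letters. Thus
\[
z=s/\eps,\qquad\pd_t=\eps^2\ell\,\pd_\tau,\qquad\B=(-p-\sigma\kappa)\circ X+\sigma-\tfrac12.
\]
Write $dS=\rho\,dz\,d\theta$. The slip $b=v-\pd_tX=b^zX_z+b^\theta X_\theta$ is tangent to $\Gamma_t$, and the material derivative on $\Gamma_t$ is $D_t=\pd_t+b^a\pd_a$, where $a\in\{z,\theta\}$.

A variation $\dot h$ produces the normal displacement $f=(e_r\cdot N)\dot h$ and an Eulerian variation $\dot\varphi$ of the potential. Let $\psi=-\dot\varphi|_{\Gamma_t}$. Let $\DN$ be the positive Dirichlet--Neumann operator of $\Omega_t$, defined through harmonic extension in $\dot H^1$. It is invertible, because $\Omega_t$ is an exterior domain.

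The variation $Y$ of the position of a boundary particle satisfies $D_tY=\nabla\dot\varphi+(Y\cdot\nabla)v$ and $Y\cdot N=f$. Moreover, $Y\cdot D_tN=-N\cdot(Y^\top\cdot\nabla)v$, where $\top$ denotes the tangential part. Since $\Div v=0$, it follows that $D_tf+f\Div_{\Gamma_t}v=\DN\psi$. Equivalently,
\begin{equation}\label{lin1}
\pd_t(\rho f)+\pd_a(b^a\rho f)=\rho\DN\psi.
\end{equation}
The normal variation of $\kappa$ is $-\Delta_{\Gamma_t}f-|\mathrm{II}|^2f$, with $\mathrm{II}$ the second fundamental form. Hence
\begin{equation}\label{lin2}
\B'\dot h=-D_t\psi+\sigma\Delta_{\Gamma_t}f-qf,\qquad q:=N\cdot\nabla p-\sigma|\mathrm{II}|^2-\frac{e_r^\top\cdot\nabla_{\Gamma_t}\B}{e_r\cdot N}.
\end{equation}

Introduce
\[
U=(F,P)=(\lambda^{-1/2}\rho f,\ \lambda^{1/2}\psi),\qquad\nu=\frac{\pd_t\lambda}{2\lambda}.
\]
With $\Psi$ the harmonic extension of $P$, define
\begin{equation}\label{Q}
Q(U)=\frac1\lambda\int_{\Omega_t}|\nabla\Psi|^2dx+\int_{\Gamma_t}\big(\sigma|\nabla_{\Gamma_t}f|^2+qf^2\big)dS+2\int F\,(b^a\pd_aP-\nu P)\,dz\,d\theta.
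\end{equation}
By \eqref{lin1}, \eqref{lin2} and the invertibility of $\DN$, the equation $\B'\dot h=g$ is equivalent to
\begin{equation}\label{ham}
\pd_tU=\LL_0U-(0,\lambda^{1/2}g),\qquad\LL_0U:=\tfrac12\big(\nabla_PQ,\,-\nabla_FQ\big),
\end{equation}
where the gradients are taken in $L^2(dz\,d\theta)$. In particular, $Q(\LL_0U,U)=0$.

\section{Linear Systems}\label{sec:lin}

\subsection{Linearized problem for the central curve}

\begin{prop}\label{prop:fil}
If $\beta$ is small enough, depending only on $\gamma_0$ and its frame, then $u\mapsto\F(u)-\F(0)$ is tamely invertible on $I\times\T$ with $\Lambda=2$, for all small $\eps$.
\end{prop}

\begin{proof}
For $|\xi|\le\pi$, put
\[
m_1=\int_0^1\gamma_s(s+a\xi)\,da,\qquad m_2=\int_0^1a\,\gamma_{ss}(s+a\xi)\,da,\qquad\vartheta=\frac{\xi^2}{\xi^2+r_*^2}.
\]
Then $\gamma(s+\xi)-\gamma(s)=\xi m_1=\xi\gamma_s(s+\xi)-\xi^2m_2$, and $|m_1|$ is bounded below by embeddedness. Therefore
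\[
W_{r_*}(s)=\frac12\int_{-\pi}^\pi\frac{\gamma_s(s+\xi)\times m_2}{(\vartheta|m_1|^2+1-\vartheta)^{3/2}}\,\frac{\xi^2\,d\xi}{(\xi^2+r_*^2)^{3/2}}.
\]
The first factor is a uniformly smooth function of averages of translates of $\gamma_s$ and $\gamma_{ss}$. The measure in $\xi$ has mass at most $C(1+\beta\ell)$. Thus $\ell^{-1}W_{r_*}$ and its variations obey the product, composition and commutator estimates of a nonlinear differential operator of second order, with the additional factor $\beta+1/\ell$. In particular, \eqref{tame1} holds.

The Hessian of the second term of \eqref{H} consequently has norm at most $C(\beta+1/\ell)$ from $H^2$ to $L^2$ and from $H^3$ to $H^1$. By symmetry and interpolation, the same bound holds from $H^1$ to $H^{-1}$. This also applies to its derivative in $\tau$. The Hessian of the length, restricted to the directions $E_1,E_2$, is a differential operator with a positive definite principal part of second order. We fix $\beta$ so small that the latter dominates in these three norms.

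Let $\mathsf J$ be the rotation of $\R^2$ by a right angle. Varying $\gamma_s\times\pd_\tau\gamma$ gives the term $(\gamma_s\cdot\pd_s\gamma_0)\mathsf J\pd_\tau$, a scalar multiple of $\mathsf J\pd_s$, and terms of order zero. Since $\mathsf J\pd_s$ is symmetric,
\[
\F'(u)=(\gamma_s\cdot\pd_s\gamma_0)\,\mathsf J\,(\pd_\tau-\LL),\qquad\LL=(\gamma_s\cdot\pd_s\gamma_0)^{-1}\mathsf J^{-1}(\mathsf A+\mathsf B),
\]
where $\mathsf B$ is a multiplication operator and $\mathsf A$ is symmetric. For a large constant $C$, the form $\E(U)=\langle\mathsf AU,U\rangle+C\|U\|_{L^2}^2$ is equivalent to $\|U\|_{H^1}^2$. Moreover,
\[
\|U\|_{H^3}\le C(\|\LL U\|_{H^1}+\|U\|_{H^1}).
\]

Take $\X^j=H^{1+j}$ and $\mu=2$. The last inequality gives (L3). Commuting with $\pd_s^j$ and interpolating gives the estimates in (L1). The index is zero because, for fixed $\eps$, the nonlocal part has a smooth kernel and is a relatively compact perturbation. Finally, the term of $\E(\LL U,U)$ which is quadratic in $\mathsf AU$ vanishes by antisymmetry. Its other terms, and $(\pd_\tau\E)(U)$, are bounded by $C\|U\|_{H^1}^2$. So (L2) holds, and Lemma \ref{lem:lin} gives \eqref{tame2}.
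\end{proof}

\subsection{Linearized problem for the interface}
We keep the notation and the core units of \S\ref{sec:var}, and consider a bounded family of tubes with
\begin{equation}\label{hyp}
\lambda=\lambda(\tau),\qquad h=O(\delta).
\end{equation}
Let $\mathcal P$ be the class of families $c$ such that
\[
c=O(\eps\ell),\qquad c(\tau,s,\theta)+c(\tau,s,\theta+\pi)=O(\delta).
\]
It is preserved by differentiation, and $1+\mathcal P$ is closed under products and quotients.

\begin{lem}\label{lem:coef}
Let $g^{ab}$ be the inverse metric of $\Gamma_t$. Under \eqref{hyp},
\[
\rho/\lambda,\ g^{\theta\theta},\ b^\theta,\ q+\sigma\in1+\mathcal P,\qquad g^{zz}-\lambda^{-2},\ g^{z\theta},\ b^z=O(\eps\ell),\qquad\nu=O(\eps^2\ell).
\]
\end{lem}

\begin{proof}
With $\varpi=\pd_se_1\cdot e_2$, we have
\[
X_\theta=e_\theta+O(\delta),\qquad X_z=\lambda(1-\eps\vk\cdot e_r)\vt+\eps\varpi e_\theta+O(\delta).
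\]
Also, $N=e_r+O(\delta)$ and $|\mathrm{II}|^2=1+O(\delta)$. This proves the assertions on the metric, and the one on $\nu$ is clear.

By \eqref{expv}, $v=e_\theta+v_1+O(\delta)$, where the vector $v_1=O(\eps\ell)$ is invariant under $\theta\mapsto\theta+\pi$. Up to $O(\delta)$, the vector $\pd_tX=O(\eps\ell)$ is independent of $\theta$. Since $e_r$ and $e_\theta$ change sign under $\theta\mapsto\theta+\pi$, the assertions on $b$ follow. Finally, by \eqref{euler},
\[
N\cdot\nabla p=-N\cdot D_tv=-b^\theta e_r\cdot(-e_r+\pd_\theta v_1)+O(\delta)\in1+\mathcal P.
\]
The last term of $q$ is $O(\delta)$, because $e_r^\top=O(\delta)$ and $\B=O(\eps\ell)$.
\end{proof}

We now separate the translations. In the next lemma, $\Psi\in\dot H^1$ is any extension of $P$, not necessarily harmonic, and $Q$ is regarded as a form in $(F,\Psi)$. Define $\zeta(z)\in\R^2$ by $\Pi F=\zeta\cdot(\cos\theta,\sin\theta)$, and put
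\[
\Psi_\zeta=r^{-1}\zeta\cdot(-\sin\theta,\cos\theta),\qquad F^\flat=F-\Pi F,\qquad\Psi^\flat=\Psi-\Psi_\zeta.
\]
Let $R=r_0/\eps$, with $r_0\le r_1$ a small constant. Divide $\Omega_t$ into the region $\mathcal A=\{1<r<R\}$ and its complement $\mathcal A'$. Unlabeled norms are $L^2$ norms in the variables $z$, $(z,\theta)$ or $(z,y)$. Set
\begin{align*}
|U|_*^2&=\|F^\flat\|^2+\|F^\flat_\theta\|^2+\|F_z\|^2+\int_{\mathcal A}\big(|\nabla_y\Psi^\flat|^2+\Psi_z^2\big)dy\,dz+\int_{\mathcal A'}|\nabla\Psi|^2dx,\\
\tn U^2&=|U|_*^2+\delta\|\zeta\|^2.
\end{align*}

\begin{lem}\label{lem:Q}
If $r_0$, and then $\eps$, are small enough, there are constants $c,C>0$ such that
\[
Q(U)\ge c|U|_*^2-C\delta\|\zeta\|^2,\qquad|Q(U)|+|(\pd_\tau Q)(U)|\le C\tn U^2.
\]
The derivative is taken with $F$ and $\Psi$ fixed in the coordinates of \S\ref{sec:coord}.
\end{lem}

\begin{proof}
\emph{Step 1: the cross-section.} For fixed $z$, consider
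\[
q_0(F,\Psi)=\int_{1<r<R}|\nabla_y\Psi|^2dy+\int_\T\big(\sigma F_\theta^2+(1-\sigma)F^2+2FP_\theta\big)d\theta.
\]
The function $\Psi_\zeta$ is harmonic in $y$, and $-\pd_r\Psi_\zeta=\Psi_\zeta=\pd_\theta\Pi F$ at $r=1$. So Green's formula gives
\begin{equation}\label{q0}
q_0(F,\Psi)=q_0(F^\flat,\Psi^\flat)+2R\int_\T(\Psi^\flat\pd_r\Psi_\zeta)\big|_{r=R}\,d\theta-\frac{\pi|\zeta|^2}{R^2}.
\end{equation}
Since $\Psi_\zeta$ has zero mean in $\theta$, the middle term is at most $CR^{-1}|\zeta|\,\|\nabla_y\Psi^\flat\|_{L^2_y}$ in absolute value.

On the annulus, the Dirichlet integral of an $m$-th harmonic is at least $|m|\tanh(|m|\log R)$ times the squared $L^2$ norm of its trace on $r=1$. The cross term $2F^\flat\Psi^\flat_\theta$ only involves $|m|\ge2$, and
\[
\sup_{|m|\ge2}\frac{|m|}{\sigma m^2+1-\sigma}<1,\qquad1-\sigma>0.
\]
Hence, for large $R$, the form $q_0(F^\flat,\Psi^\flat)$ is uniformly equivalent to $\|F^\flat\|_{H^1_\theta}^2+\|\nabla_y\Psi^\flat\|_{L^2_y}^2$. Define
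\[
Q_0=\int q_0\,dz+\lambda^{-2}\Big(\sigma\|F_z\|^2+\int_{\mathcal A}\Psi_z^2\,dy\,dz\Big)+\lambda^{-1}\int_{\mathcal A'}|\nabla\Psi|^2dx.
\]
For small $\eps$ we have $1/R\le\delta^{1/2}$, and $q_0$ does not depend on $\tau$. Therefore $Q_0$ satisfies the conclusions of the lemma, with constants independent of $r_0$.

By Young's inequality, it remains to bound $Q-Q_0$ and its $\tau$-derivative by
\begin{equation}\label{goal}
C(r_0+\delta^{1/2})|U|_*^2+C\delta^{1/2}\|\zeta\|\,|U|_*+C\delta\|\zeta\|^2.
\end{equation}
The properties of the coefficients used below are preserved by $\pd_\tau$, so it suffices to treat $Q-Q_0$.

\emph{Step 2: the volume terms.} Let $j=1-\eps r\,\vk\cdot e_r$. If $h=0$, then on $\mathcal A$,
\[
\lambda^{-1}|\nabla\Psi|^2dx=\big(j|\nabla_y\Psi|^2+\lambda^{-2}j^{-1}(\Psi_z-\eps\varpi\Psi_\theta)^2\big)dy\,dz.
\]
The function $h$ changes the coefficients by $O(\delta)$, and only for $r\le2$. So the volume part of $Q-Q_0$ is the integral of $-\eps r(\vk\cdot e_r)|\nabla_y\Psi|^2$, plus terms bounded by
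\[
C\eps r|\Psi_z|\,|\nabla_{z,y}\Psi|+C\big(\eps^2r^2+\delta\mathbf 1_{r\le2}\big)|\nabla_{z,y}\Psi|^2.
\]
Insert $\nabla_y\Psi=\nabla_y\Psi_\zeta+\nabla_y\Psi^\flat$. Since $|\nabla_y\Psi_\zeta|=|\zeta|/r^2$, we have
\[
\int_\T(\vk\cdot e_r)|\nabla_y\Psi_\zeta|^2d\theta=0,\qquad\int_{\mathcal A}\eps^2r^2|\nabla_y\Psi_\zeta|^2dy\,dz\le C\eps^2\ell\|\zeta\|^2.
\]
Together with $\eps r\le r_0$, these relations give \eqref{goal}.

\emph{Step 3: the surface terms.} By Lemma \ref{lem:coef}, the surface part of $Q-Q_0$ is
\[
\int\Big(c_1F_\theta^2+c_2FF_\theta+c_3F^2+c_4FP_\theta+F_z(d_1F_z+d_2F_\theta+d_3F)+d_4FP_z-2\nu FP\Big)dz\,d\theta,
\]
with $c_i\in\mathcal P$ and $d_i=O(\delta^{1/2})$. In the first four terms, insert $F=\Pi F+F^\flat$ and $P=(\Psi_\zeta+\Psi^\flat)|_{r=1}$. A product of two first harmonics is invariant under $\theta\mapsto\theta+\pi$. Hence the terms quadratic in $\zeta$ are bounded by $C\delta\|\zeta\|^2$. The others obey \eqref{goal}, since the trace of $\Psi^\flat_\theta$ is bounded in $L^2_zH^{-1/2}_\theta$ by $C|U|_*$. The terms with $d_1,d_2,d_3$ obey \eqref{goal} directly.

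For the term with $d_4$, write
\[
P=\int_1^2\big(\Psi-(2-r)\pd_r\Psi^\flat-(2-r)\pd_r\Psi_\zeta\big)dr.
\]
As $\|\zeta_z\|\le\|F_z\|$, this gives $\|P_z\|_{H^{-1}}\le C|U|_*$, while $\|F\|_{H^1}\le C(|U|_*+\|\zeta\|)$. Finally, the second inequality of \eqref{trace} has the same form in core units. It bounds the last term by $C\eps^2\ell^{3/2}(|U|_*+\|\zeta\|)^2$.
\end{proof}

From now on, $\Psi$ is again the harmonic extension. Let $\mathcal J=\pd_\theta\Pi$, and define the angular momentum of the first harmonics by
\[
\mathcal M(U)=-\int F\,\mathcal JP\,dz\,d\theta.
\]

\begin{prop}\label{prop:energy}
For a large constant $M$ and small $\eps$, the form $\E=Q+M\delta\mathcal M$ is uniformly equivalent to $\tn U^2$, and
\begin{equation}\label{energy}
|(\pd_\tau\E)(U)|\le C\E(U),\qquad|\E(\LL_0U,U)|\le C\delta\,\E(U).
\end{equation}
\end{prop}

\begin{proof}
We have $|\mathcal M(U)-\pi\|\zeta\|^2|\le C\|\zeta\|\,|U|_*$. So the equivalence follows from Lemma \ref{lem:Q}.

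When $Q$ is differentiated at fixed $(F,P)$, the variation of $\Psi$ does not contribute, because it vanishes on the boundary and $\Psi$ is harmonic. As $\mathcal M$ is independent of $\tau$, Lemma \ref{lem:Q} gives the first bound in \eqref{energy}.

Since $\mathcal J$ is antisymmetric and $Q(\LL_0U,U)=0$, equation \eqref{ham} gives
\[
2\E(\LL_0U,U)=-M\delta\,Q(U,\mathcal JU).
\]
Because $\Psi$ is harmonic, we may use any extension of $\mathcal JP$ in $Q(U,\mathcal JU)$. Choose $\chi\mathcal J\Psi$, where $\chi(r)$ equals $1$ for $r\le R/2$, vanishes near $R$, and satisfies $|\chi'|\le C/R$. The translation potential associated with $\mathcal JF$ is $\mathcal J\Psi_\zeta$, and
\[
\chi\mathcal J\Psi-\mathcal J\Psi_\zeta=\chi\mathcal J\Psi^\flat+(\chi-1)\mathcal J\Psi_\zeta.
\]
On $\mathcal A$, both $\nabla_y\mathcal J\Psi^\flat$ and $r^{-1}\mathcal J\Psi^\flat$ are bounded in $L^2$ by $\|\nabla_y\Psi^\flat\|$. The $y$-gradient of the last term is bounded by $C\|\zeta\|/R$, and $\|\pd_z(\chi\mathcal J\Psi)\|\le\|\Psi_z\|$. Thus $\tn{(\mathcal JF,\chi\mathcal J\Psi)}\le C\tn U$. Polarizing the upper bound of Lemma \ref{lem:Q} yields $|Q(U,\mathcal JU)|\le C\tn U^2$.
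\end{proof}

\begin{prop}\label{prop:tube}
Take a bounded family of tubes on $[-\tau_0,T]$ satisfying \eqref{hyp}. With the framed curve fixed, the map $u\mapsto\B(h+u)-\B(h)$ is tamely invertible with $\Lambda=1/\eps$.
\end{prop}

\begin{proof}
Restrict to $\|u\|_d\le\eps^3$, with $d$ large. The preceding estimates use finitely many derivatives, so they hold uniformly for the tubes with height $h+u$. The map preserves $\C$, since $\B$ is local in time. Let $\X^j=H^{1+j}\times H^{\frac12+j}$ in the variables $(z,\theta)$, let $\mu=\frac32$, and let $\LL=(\eps^2\ell)^{-1}\LL_0$.

\emph{Verification of} (L2). An extension supported in $r\le2$ shows that $\|\nabla\Psi\|\le C\|P\|_{H^{1/2}}$. With the trace theorem and \eqref{trace}, we get
\begin{equation}\label{norms}
\tn U\le C\|U\|_{\X^0},\qquad\|U\|_{\X^0}\le C(\tn U+\|U\|),\qquad\|U\|_{\X^0}\ple\tn U.
\end{equation}
Since $\delta/(\eps^2\ell)=\frac12\log\Lambda$, Proposition \ref{prop:energy} gives (L2).

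\emph{Verification of} (L3). The collar $1\le r\le3$ is covered, with bounded overlap, by unit balls in which the geometry is uniformly smooth. Summing the local boundary regularity estimates for the Dirichlet and Neumann problems gives
\[
\|\DN P\|_{H^1}+\|(\pd_\tau\DN)P\|_{H^1}\le C\|P\|_{H^2},\qquad\|P\|_{H^2}\le C(\|\DN P\|_{H^1}+\|P\|_{H^{1/2}}),
\]
and $\|\DN P\|\le C\|P\|_{H^{3/2}}$. For $\pd_\tau\DN$ we have used that, in the fixed coordinates, $\pd_\tau\Psi$ has zero trace and $\|\nabla\pd_\tau\Psi\|\le C\|\nabla\Psi\|$.

Up to an operator uniformly bounded from $\X^1$ to $\X^0$, we have
\begin{equation}\label{principal}
\LL_0U=\big(\lambda^{-1}\rho\DN P,\ \sigma\lambda\Delta_{\Gamma_t}(F/\rho)\big).
\end{equation}
Hence $\|(\pd_\tau\LL_0)U\|_{\X^0}\le C\|U\|_{\X^{3/2}}$ and $\|\LL_0U\|\le C\|U\|_{\X^1}$. By ellipticity and \eqref{norms},
\[
\|U\|_{\X^{3/2}}\le C(\|\LL_0U\|_{\X^0}+\|U\|_{\X^1})\le C(\tn{\LL_0U}+\|U\|_{\X^1}).
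\]
Interpolation replaces $\X^1$ by $\X^0$ on the right, and (L3) follows.

\emph{Verification of} (L1) \emph{and} \eqref{tame1}. In the fixed coordinates, the problems for $\varphi$ and $\Psi$ are uniformly elliptic. Their coefficients depend on $u$ only in the collar, where they are smooth functions of $u$ and its first derivatives. Differentiate these problems in $\tau$, in the tangential variables, and with respect to $u$. At each step, apply the Lax--Milgram lemma and the local regularity estimates just used, and bound the products by interpolation. This gives the usual tame estimates for $\varphi$, for $\DN$ and for their variations, as well as the tame elliptic estimates for \eqref{principal}.

The constants in these estimates involve $\eps$ only through the period $2\pi/\eps$, the rescaling of the variables, and \eqref{trace}. They are therefore polynomial in $1/\eps$. Near the tube, $w$ and $\mathfrak q$ are smooth, independent of $u$, and have polynomially bounded derivatives. The remaining ingredients of $\B$ and $\LL_0$ are local. Thus \eqref{tame1} and the estimates in (L1) hold. The index is zero, since $\LL_0$ is a compact perturbation of the operator in \eqref{principal}, whose two entries have index zero.

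Lemma \ref{lem:lin} now solves \eqref{ham} with tame bounds. Since $\dot h=\lambda^{1/2}F/(\rho\,e_r\cdot N)$, we obtain \eqref{tame2}.
\end{proof}

\section{Nonlinear Problems}\label{sec:non}

\subsection{Approximate solutions}

\begin{prop}\label{prop:app}
There is a bounded family of tubes on $[-\tau_0,T]$ which satisfies \eqref{hyp}, $\gamma-\gamma_0=O(1/\ell)$, and $\B=O(\eps^K)$ for every $K$.
\end{prop}

\begin{proof}
Let $\chi_1(\tau)$ vanish near $-2\tau_0$ and equal $1$ on $[-\tau_0,T]$. Recall that $\F(0)=O(1/\ell)$. By Proposition \ref{prop:fil} and Lemma \ref{lem:nm}, for small $\eps$ there is $u^0\in\C$ with
\[
\F(u^0)=(1-\chi_1)\F(0),\qquad u^0=O(1/\ell).
\]
Let $\mathcal I_0$ be the right inverse of $\F'(u^0)$. By \eqref{tame2}, it maps families of size $O(a)$ in $\C$ to families of size $O(a)$. Starting from $u^0$ and $\eta^0=0$, define
\begin{gather*}
g^n=\F(u^n)-\F(u^0)-\eps^\beta\chi_1\RR_1(u^n,\eta^n),\\
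u^{n+1}=u^n-\mathcal I_0g^n,\qquad\eta^{n+1}=\eps\ell^2\RR_2(u^n,\eta^n).
\end{gather*}
We claim that, for each fixed $n$ and small $\eps$,
\begin{equation}\label{ind}
g^n,\quad u^{n+1}-u^n,\quad\eta^{n+1}-\eta^n\quad\text{are }O(\eps^{\beta(n+1)}).
\end{equation}
This is clear for $n=0$. If it holds up to $n$, then $u^n-u^0$ and $u^{n+1}-u^0$ are $O(\eps^\beta)$. Moreover,
\begin{align*}
g^{n+1}={}&\F(u^{n+1})-\F(u^n)-\F'(u^0)(u^{n+1}-u^n)\\
&-\eps^\beta\chi_1\big(\RR_1(u^{n+1},\eta^{n+1})-\RR_1(u^n,\eta^n)\big).
\end{align*}
Taylor's formula and \eqref{lip} show that $g^{n+1}=O(\eps^{\beta(n+2)})$. The bound on $\mathcal I_0$ and \eqref{lip} give the other two assertions, which proves \eqref{ind}.

By \eqref{split}, the $n$-th tube has $\B=O(\eps^{\beta(n+1)})$ on $[-\tau_0,T]$. We also have $\eta^1=O(\eps\ell^2)$, $u^n-u^1=O(\eps^{2\beta})$ and $\eta^n-\eta^1=O(\eps^{1+\beta}\ell^2)$ for $n\ge1$. So there are $\eps_n\downarrow0$ such that, for $\eps\le\eps_n$ and on this interval,
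\[
\|u^n-u^1\|_n\le\eps^\beta,\qquad\|\eta^n-\eta^1\|_n\le\eps\ell^2,\qquad\|\B\|_n\le\eps^{\beta n}.
\]
Use the $n$-th tube when $\eps_{n+1}<\eps\le\eps_n$. This family has $\gamma-\gamma_0=O(1/\ell)$, $h=O(\delta)$, and $\B=O(\eps^K)$ for every $K$.

Finally, reparametrize by normalized arclength from the point $s=0$. This change of variable is $s+O(1/\ell)$. It does not alter the surfaces or the fields \eqref{vp}, so all the bounds persist, and now $\lambda=\lambda(\tau)$.
\end{proof}

\subsection{The original problem}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take the family of Proposition \ref{prop:app}, and call its height function $h_a$. Let $\chi_2(\tau)$ vanish near $-\tau_0$ and equal $1$ on $[0,T]$. By Proposition \ref{prop:tube} and Lemma \ref{lem:nm} with $\Lambda=1/\eps$, the equation
\[
\B(h_a+u)-\B(h_a)=-\chi_2\B(h_a)
\]
has a smooth solution for small $\eps$, and $u=O(\eps^K)$ for every $K$. Put $h=h_a+u$. Then $\B=0$ on $[0,T]$, so \eqref{vp} is a solution to \eqref{euler}--\eqref{param}. The bounds on $\gamma$, $e_i$ and $h$ hold by construction. By \eqref{expv} and \eqref{geo},
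\[
(N\times v)\,dS=\big(\gamma_s+O(\eps\ell)\big)\,ds\,d\theta,
\]
which proves \eqref{conv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Apply $\Pi$ to \eqref{expB}. Since $\B=0$ and $\Pi L=0$, we obtain $(\pd_t\gamma-V_\eps)\cdot e_\theta=O(\eps\ell^2)$, which is the first estimate. By \eqref{V}, the function $g_0$ in the proof of Proposition \ref{prop:exp} is then $O(1)$. Hence $\|\nabla(\chi\varphi_0)\|_{L^2}\le C\eps$, and \eqref{phi} gives the second estimate.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:lin}}

We use Kato's theorem \cite[Chapter 5, Theorems 4.8 and 5.3]{Pa} in the following form. Suppose that $\LL(\tau)$ is a stable family of generators on a Banach space, with a common domain on which it is strongly $C^1$. Then, for $C^1$ forcing and zero initial data, there is a unique classical solution. Stability is preserved by bounded perturbations.

By (L2), $\LL-\omega$ is dissipative for $\E$ and injective when $\omega$ is large. By (L1), it is then an isomorphism from $\X^{j+\mu}$ to $\X^j$ for every $j$. The Lumer--Phillips theorem shows that it generates a contraction semigroup for $\E$. The bound on $\pd_\tau\E$ makes the family stable, so Kato's theorem applies.

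To obtain regularity, put $\mathcal K=(\pd_\tau\LL)(\LL-\omega)^{-1}$, which is bounded on $\X^0$ and smooth in $\tau$. If $Z$ solves
\[
\pd_\tau Z=(\LL+\mathcal K)Z+\pd_\tau g-(\mathcal K+\omega)g,\qquad Z(a)=0,
\]
then $U=(\LL-\omega)^{-1}(Z-g)$ solves the original problem. The equation for $Z$ is again governed by a smooth stable family with domain $\X^\mu$, and $U$ has one more time derivative than $Z$. By induction, $U$ is smooth in $\tau$. The isomorphism property and the equation then give $U\in\C$.

For the estimates, enlarge $d$ if necessary, and put $U_n=\pd_\tau^nU$ and $D_n=\|g\|_{n+d}+\|u\|_{n+d}\|g\|_d$. Interpolation gives $[u]_iD_n\le CD_{i+n}$ for $i\ge0$. We have
\begin{equation}\label{Un}
U_{n+1}=\LL U_n+n(\pd_\tau\LL)U_{n-1}+\sum_{i=2}^n\binom ni(\pd_\tau^i\LL)U_{n-i}+\pd_\tau^ng.
\end{equation}
We claim that, uniformly in $\tau$ and with $U_{-1}=0$,
\begin{equation}\label{claim}
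\|U_n\|_{\X^0}+\|U_{n-1}\|_{\X^\mu}\ple D_n.
\end{equation}
Suppose that this holds for smaller indices. By (L1), the last two terms of \eqref{Un} have $\X^0$-norm $\ple D_n$. If $n\ge1$, the same is true of $\LL U_{n-1}-U_n$, by \eqref{Un} with $n-1$ in place of $n$. Hence (L2) and (L3) give, for every $n\ge0$,
\[
\frac d{d\tau}\E(U_n)^{1/2}\le C_n(\log\Lambda)\,\E(U_n)^{1/2}+\Lambda^{K_n}D_n.
\]
Gronwall's inequality costs only a power of $\Lambda$. This bounds $U_n$, and the elliptic estimate bounds $U_{n-1}$ in $\X^\mu$. So \eqref{claim} holds.

Finally, read \eqref{Un} as an elliptic equation for $U_n$. Since $\mu\ge1$, assumption (L1) and induction on $j$, and for each $j$ on $n$, give $\|U_n\|_{\X^{j+\mu}}\ple D_{n+j+1}$. Sobolev embedding completes the proof. \qed

\section{Proof of Lemma \ref{lem:nm}}

We follow the scheme of Saint Raymond \cite{SR} and keep track of the constants. Take a Schwartz function supported in $[0,\infty)$, with integral one and all other moments zero. It is obtained by averaging the dilates of a bump function against the function in \cite[Chapter VI, \S3.2, Lemma 1]{St}. Extend the elements of $\C$ by zero to $\tau<a$, and convolve in each variable with this kernel at scale $1/\vartheta$. This gives operators $S_\vartheta:\C\to\C$ such that, for $n\ge n'$ and $\vartheta\ge1$,
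\[
\|S_\vartheta\xi\|_n\le C\vartheta^{n-n'}\|\xi\|_{n'},\qquad\|\xi-S_\vartheta\xi\|_{n'}\le C\vartheta^{n'-n}\|\xi\|_n.
\]
Let $\vartheta_j=\Lambda^{(5/4)^j}$ and $u_0=0$, and define
\[
g_j=g-\Phi(u_j),\qquad\xi_j=\mathcal I(u_j)g_j,\qquad u_{j+1}=u_j+S_{\vartheta_j}\xi_j.
\]

Suppose that, up to the index $j$, the iterates lie in the ball and $\|g_i\|_d\le1$. Then $\|\xi_j\|_0\ple\|g_j\|_d$. For fixed $n$, the quantity $A_j=\|u_j\|_{n+2d}+\|g\|_{n+d}$ satisfies $\|\xi_j\|_n\ple A_j$ and $A_{j+1}\le\Lambda^K\vartheta_j^{2d}A_j$. Since $\prod_{i<j}\vartheta_i\le\vartheta_j^4$, and $\Lambda^{Kj}\ple\vartheta_j$ uniformly in $j$, we obtain
\begin{equation}\label{nm1}
\|\xi_j\|_n\ple\vartheta_j^{8d+1}\|g\|_{n+d},\qquad\|u_{j+1}-u_j\|_n\ple\vartheta_j^n\|g_j\|_d.
\end{equation}
If $u_{j+1}$ also lies in the ball, Taylor's formula gives, for every integer $M\ge0$,
\begin{equation}\label{nm2}
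\|g_{j+1}\|_d\ple\|\xi_j-S_{\vartheta_j}\xi_j\|_{2d}+\|S_{\vartheta_j}\xi_j\|_{2d}^2\ple\vartheta_j^{-M}\|g\|_{M+11d+1}+\vartheta_j^{4d}\|g_j\|_d^2.
\end{equation}

Take $M=10d$, $n_1=21d+1$ and $\varsigma=\Lambda^K\|g\|_{n_1}$, with $K$ large and then $K_1$ much larger. By induction, \eqref{nm1} and \eqref{nm2} give
\[
\|g_j\|_d\le\varsigma\vartheta_j^{-8d},\qquad\|u_{j+1}-u_j\|_{2d}\ple\varsigma\vartheta_j^{-6d}.
\]
In particular, all iterates stay in the ball.

Suppose now that $\|g_j\|_d\ple\vartheta_j^{-k}\|g\|_{n'}$ for all $j$, with some $k\ge8d$ and some $n'$. Since $\|g\|_{n'}\ple1$, estimate \eqref{nm2} gives the same bound with a larger $n'$ and with $k$ replaced by $\frac45(2k-4d)\ge\frac65k$. So such a bound holds for every $k$. By \eqref{nm1}, the sequence $u_j$ converges in every $C^n$, and its limit has the stated properties. \qed

\end{document}
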